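# Quantum Ising models up to the uniqueness threshold: Zeros and algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the temperature at which the partition function of the quantum Ising model becomes hard to approximate. Consider $n$ qubits on a graph of maximum degree $\Delta\ge3$, with Ising couplings of either sign and magnitude at most $1$, and with arbitrary transverse and longitudinal fields. We give a deterministic fully polynomial time approximation scheme (FPTAS) at every inverse temperature $\beta$ with $(\Delta-1)\tanh\beta<1$. Beyond this point the problem is hard even without fields. The best previous algorithm known to us for this class, due to Crosson and Slezak, is randomized and requires $\beta\le 1/(2\Delta+4)$.

Our result holds more generally whenever Fisher's self-avoiding walk series and the total coupling at each qubit are bounded. The exponent of the running time depends only on these two bounds, and not on the degree or the fields. The main step is a zero-freeness theorem: in this regime, the partition function remains non-zero under every sufficiently small local perturbation, Hermitian or not. On bounded degree graphs this also gives an FPTAS for nearby Hamiltonians that have a sign problem.

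## 1. Introduction

### 1.1 Background and related work

For the classical Ising model on graphs of maximum degree $\Delta$, the complexity of approximating the partition function changes at the uniqueness threshold of the $\Delta$-regular tree,
$$\beta_c(\Delta):=\operatorname{artanh}\frac1{\Delta-1}.$$
For $\beta<\beta_c(\Delta)$, Weitz's method gives an FPTAS [22, 24], and the zero-field partition function has no nearby complex zeros [13]. For $\beta>\beta_c(\Delta)$, the anti-ferromagnetic model has no randomized approximation scheme (FPRAS) unless $\mathrm{NP}=\mathrm{RP}$ [8, 20].

We ask where this transition lies when the fields are quantum. Let $V$ be a set of $n$ qubits, and let $\mathsf X_v,\mathsf Y_v,\mathsf Z_v$ be the Pauli matrices on qubit $v$. A *quantum Ising Hamiltonian* is an operator
$$H=H_{\rm loc}+H_J,\qquad H_{\rm loc}=\sum_{v\in V}h_v,\qquad H_J=-\sum_{\{u,v\}}J_{uv}\mathsf Z_u\mathsf Z_v, \tag{1}$$
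where the $J_{uv}$ are real and $h_v$ is any Hermitian operator on qubit $v$. The pairs with $J_{uv}\ne0$ are the edges of the interaction graph $G$. We absorb the inverse temperature into the Hamiltonian and write $Z(H):=\operatorname{tr}e^{-H}$. Unit couplings at inverse temperature $\beta$ thus correspond to $|J_{uv}|\le\beta$. This class contains the transverse-field spin glasses used in quantum annealing.

Bravyi [3] gave an FPRAS for the ferromagnetic transverse-field model at all temperatures. For arbitrary signs and fields, Crosson and Slezak [5] obtained an FPRAS from path integral Monte Carlo when $\beta\le1/(2\Delta+4)$. General local Hamiltonians have been treated by complex-analytic methods. Harrow, Mehraban and Soleimanifar [10] gave a quasi-polynomial algorithm at high temperature, and Mann and Helmuth [15] gave an FPTAS for $\beta\le1/(e^4\Delta)$. These results leave a gap of more than a factor of two below $\beta_c(\Delta)$, in which quantum fields might have made the problem hard. We show that they do not.

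Our hypothesis is the one Fisher [7] used to bound the classical critical temperature.

**Definition 1.1.** Let $K,B\ge1$. Non-negative edge weights $(b_{uv})$ are *$(K,B)$-subcritical* if, for every vertex $v$,
$$\sum_u b_{uv}\le B\qquad\text{and}\qquad \sum_{p}\ \prod_{e\in p}\tanh b_e\le K .$$
The second sum is over self-avoiding walks $p$ starting at $v$, including the walk of length zero. The Hamiltonian (1) is $(K,B)$-subcritical if the weights $|J_{uv}|$ are.

A *$k$-local perturbation* is an operator $W=\sum_XW_X$, where $W_X$ acts on a set $X$ of qubits with $1\le|X|\le k$. The sets $X$ need not be related to $G$, and the $W_X$ need not be Hermitian. Put $\|W\|_{\rm loc}:=\max_v\sum_{X\ni v}\|W_X\|$.

**Theorem 1.2.** *Fix $K,B\ge1$ and $k\ge2$, and let*
$$\kappa=\kappa(K,B,k):=\frac{1}{1200\,kK^2\,(8e^{2B})^k}.$$
*If $H$ is a $(K,B)$-subcritical quantum Ising Hamiltonian and $W$ is a $k$-local perturbation with $\|W\|_{\rm loc}\le\kappa$, then*
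$$|Z(H+W)|\ \ge\ 2^{-n}Z(H)\ >\ 0 .$$

The radius $\kappa$ does not depend on $n$, on the degree, or on the fields $h_v$.

**Remark 1.** Suppose that $G$ has maximum degree at most $\Delta$, where $\Delta\ge3$, that $|J_{uv}|\le\beta$, and that $(\Delta-1)\tanh\beta\le1-\delta$. At most $\Delta(\Delta-1)^{\ell-1}$ self-avoiding walks of length $\ell\ge1$ start at any vertex. Also $\tanh\beta\le1/2$, so $\beta\le1.1\tanh\beta$. Hence $H$ is $(1+\frac{3}{2\delta},\,2)$-subcritical, whatever the value of $\Delta$.

**Remark 2.** For subgraphs of a lattice with connective constant $\mu$, it suffices that $\mu\tanh\beta<1$. On $\mathbb Z^2$ one has $\mu<2.68$ [18], which allows $\beta\le0.39$. For comparison, $\beta_c(4)\approx0.347$, and the bound of [5] is $1/12$.

### 1.2 Algorithmic consequences

Our first algorithm needs no degree bound, so it also applies to long-range couplings.

**Theorem 1.3.** *Fix $K,B\ge1$. There is a deterministic algorithm which, given a $(K,B)$-subcritical quantum Ising Hamiltonian $H$ and $\varepsilon\in(0,1/2)$, approximates $Z(H)$ within a factor $e^{\pm\varepsilon}$ using $(n/\varepsilon)^{O_{K,B}(1)}$ operations.*

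Here an operation is an arithmetic operation, a comparison, or an evaluation of $\exp$, $\log$ or a square root on real numbers. With a degree bound, we can include perturbations and count bit operations.

**Theorem 1.4.** *Fix $K,B,k$ as in Theorem 1.2, and an integer $D$. There is an FPTAS for $Z(H+W)$ on instances with rational data such that:*

- *$H$ is a $(K,B)$-subcritical quantum Ising Hamiltonian;*
- *$W$ is Hermitian and $k$-local, with $\|W\|_{\rm loc}\le\kappa/4$;*
- *each qubit belongs to at most $D$ non-zero terms of $H_J$ and $W$.*

The operator $H+W$ need not be stoquastic, so its path integral may have negative or complex weights. Taking $W=0$ locates the computational transition.

**Corollary 1.5.** *Fix $\Delta\ge3$ and $\beta>0$. Consider quantum Ising Hamiltonians with arbitrary fields, maximum degree at most $\Delta$, and $|J_{uv}|\le\beta$.*

1. *If $\beta<\beta_c(\Delta)$, there is an FPTAS for $Z(H)$.*
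2. *If $\beta>\beta_c(\Delta)$, there is no FPRAS for $Z(H)$ unless $\mathrm{NP}=\mathrm{RP}$.*

Item 1 follows from Theorem 1.4 and Remark 1. Item 2 is due to Sly and Sun [20] and to Galanis, Štefankovič and Vigoda [8]. They prove it with $h_v=0$ and with every edge coupling equal to $-\beta'$, for any fixed $\beta'>\beta_c(\Delta)$.

### 1.3 Technical overview

The Suzuki–Trotter formula [21] turns $H$ into a classical spin system on $G$. The spin of a qubit is its whole trajectory in imaginary time, called its *worldline*. The fields affect only the a priori law of each worldline, and the interaction across an edge is bounded by $|J_{uv}|$. The number of spin values is unbounded, however, so Weitz's reduction to a tree is not available.

In its place we use the vertex-splitting recurrence for multi-spin systems [9, 16], together with a form of Birkhoff's contraction inequality [2]. This loses exactly a factor $\tanh|J_{uv}|$ per edge, for any number of spin values. For real classical systems, contraction along self-avoiding walks appears in the work of Ihler [11], and contraction-based algorithms for multi-spin systems are given by Li and Yang [12]. To pass to complex weights we use the method of Liu, Sinclair and Srivastava [14]. It compares complex ratios of partition functions with their real counterparts, by induction on the number of unpinned vertices. Complex versions of Birkhoff's theorem were developed by Rugh [19], but an elementary estimate will be enough here.

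A quantum perturbation raises a further difficulty, because it does not simply reweight worldlines. For example, if $h_v$ is diagonal then the worldline of $v$ is constant, whereas $W$ can make it jump. We represent $W$ by *defects*. These are complex measures of small total variation that replace the a priori law on a set of qubits, and they may be singular with respect to that law. Our induction uses only the total variation of the defects. This is why $\kappa$ is independent of the fields.

Theorem 1.4 then follows by the interpolation method of Barvinok [1] and Patel and Regts [17]. For Theorem 1.3 we use a high-temperature algorithm of Yin and Zhang [23] and, as they do, extrapolate from its output. Their algorithm needs polynomially many spin values. We supply these by proving a Trotter bound that is uniform in the fields, and then replacing each worldline law by a short deterministic list.

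#### 1.3.1 Comparison with Dobrushin's condition

Dobrushin's criterion [6], applied to worldlines, gives uniqueness when $\Delta\tanh\beta<1$. This has the right asymptotics for large $\Delta$, but misses the threshold for every fixed $\Delta$. For $\Delta=3$ it gives $\beta<0.347$, whereas $\beta_c(3)\approx0.549$. It also concerns positive weights, so it does not directly apply to $H+W$.

## 2. Preliminaries

### 2.1 Worldlines

Conjugating each qubit by a diagonal unitary preserves $H_J$, all traces, and the supports and norms of the terms of $W$. Whenever we use worldlines, we may therefore assume that each $h_v$ is real with non-positive off-diagonal entries. For $N\ge1$, the matrix $T_v:=e^{-h_v/N}$ is then positive definite and has non-negative entries.

A worldline is a map $\sigma:\mathbb Z/N\mathbb Z\to\{\pm1\}$. Define
$$\pi_v^N(\sigma):=\frac{\prod_{j=1}^NT_v(\sigma(j-1),\sigma(j))}{\operatorname{tr}e^{-h_v}},\qquad \langle\sigma,\sigma'\rangle:=\frac1N\sum_{j=1}^N\sigma(j)\sigma'(j).$$
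Then $\pi_v^N$ is a probability distribution, and it is invariant under cyclic shifts. Let $Z_0:=\prod_v\operatorname{tr}e^{-h_v}$. Expanding the trace in the standard basis gives
$$Z_N:=\operatorname{tr}\big(e^{-H_{\rm loc}/N}e^{-H_J/N}\big)^N=Z_0\ \mathbb E\exp\Big(\sum_{\{u,v\}}J_{uv}\langle\sigma_u,\sigma_v\rangle\Big), \tag{2}$$
where the $\sigma_v\sim\pi_v^N$ are independent. By the Lie product formula, $Z_N\to Z(H)$.

We will also use Hölder's inequality for Schatten norms in the following form. For $T$ positive semidefinite and any matrices $O_j$,
$$|\operatorname{tr}(TO_1TO_2\cdots TO_N)|\le\operatorname{tr}(T^N)\prod_j\|O_j\|. \tag{3}$$

### 2.2 Spin systems with defects

A *spin system* on $G$ has a finite set $S_v$ and a probability vector $\pi_v$ on $S_v$ for each vertex $v$. Entries of $\pi_v$ may vanish. Each edge carries a real potential $\phi_{uv}:S_u\times S_v\to[-b_{uv},b_{uv}]$. We write
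$$\theta_{uv}:=\tanh b_{uv},\qquad S_U:=\prod_{v\in U}S_v,\qquad \pi_U:=\bigotimes_{v\in U}\pi_v .$$

For $v\in U\subseteq V$, let $\chi_U(v)$ be the sum of $\prod_{e\in p}\theta_e$ over self-avoiding walks $p$ from $v$ in $G[U]$. Splitting off the first step gives
$$\chi_U(v)=1+\sum_{u\in U-v}\theta_{uv}\,\chi_{U-v}(u), \tag{4}$$
where $\theta_{uv}=0$ for non-edges. If $(b_{uv})$ is $(K,B)$-subcritical, then $1\le\chi_U(v)\le K$.

A family of *defects* consists of a function $m_P:S_P\to\mathbb C$ for each non-empty $P\subseteq V$. Put $\|m_P\|_1:=\sum_\alpha|m_P(\alpha)|$, and define a complex measure on $S_U$ by
$$\Lambda_U:=\sum_{\mathcal P}\ \Big(\bigotimes_{P\in\mathcal P}m_P\Big)\otimes\pi_{U\setminus\bigcup\mathcal P}.$$
The sum is over all families $\mathcal P$ of pairwise disjoint non-empty subsets of $U$, including the empty family.

**Definition 2.1.** A *boundary condition* $\eta$ on $U$ assigns a spin $\eta_{vw}\in S_w$ to each edge $vw$ with $v\in U$ and $w\notin U$. Different edges at $w$ may receive different spins. For $\sigma\in S_U$, let
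$$E_{U,\eta}(\sigma):=\sum_{uv\subseteq U}\phi_{uv}(\sigma_u,\sigma_v)+\sum_{v\in U,\,w\notin U}\phi_{vw}(\sigma_v,\eta_{vw}),$$
where both sums are over edges. Define
$$\Xi(U,\eta):=\sum_\sigma\Lambda_U(\sigma)e^{E_{U,\eta}(\sigma)},\qquad \Xi^0(U,\eta):=\sum_\sigma\pi_U(\sigma)e^{E_{U,\eta}(\sigma)},\qquad Q(U,\eta):=\frac{\Xi(U,\eta)}{\Xi^0(U,\eta)}.$$

We have $\Xi^0>0$ always, and $Q=1$ when $U=\emptyset$. When $U=V$ there are no boundary edges, and we omit $\eta$.

For $P\subseteq U$ and $\alpha\in S_P$, let $\eta^\alpha$ be the following boundary condition on $U\setminus P$. It agrees with $\eta$ on edges leaving $U$, and it gives the spin $\alpha_w$ to each edge ending at $w\in P$. Define the positive numbers
$$r_\eta(\alpha):=\frac{1}{\Xi^0(U,\eta)}\sum_{\sigma\in S_{U\setminus P}}\pi_{U\setminus P}(\sigma)\,e^{E_{U,\eta}(\alpha,\sigma)} .$$
For a given $v\in U$, the vector $\mu_\eta(s):=\pi_v(s)r_\eta(s)$ is the marginal distribution of $v$ in the system without defects.

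**Lemma 2.2.** *For every $v\in U$,*
$$Q(U,\eta)=\sum_{s\in S_v}\mu_\eta(s)\,Q(U-v,\eta^s)+\sum_{P:\,v\in P\subseteq U}\ \sum_{\alpha\in S_P}m_P(\alpha)\,r_\eta(\alpha)\,Q(U\setminus P,\eta^\alpha). \tag{5}$$

*Proof.* Sorting the families $\mathcal P$ by the member, if any, that contains $v$ gives
$$\Lambda_U=\pi_v\otimes\Lambda_{U-v}+\sum_{v\in P\subseteq U}m_P\otimes\Lambda_{U\setminus P}.$$
The difference $E_{U,\eta}(\alpha,\sigma)-E_{U\setminus P,\eta^\alpha}(\sigma)$ does not depend on $\sigma$. Therefore
$$\sum_\sigma\Lambda_{U\setminus P}(\sigma)e^{E_{U,\eta}(\alpha,\sigma)}=\Xi^0(U,\eta)\,r_\eta(\alpha)\,Q(U\setminus P,\eta^\alpha).$$
Apply this to each term, with $P=\{v\}$ for the first. ∎

### 2.3 Analytic continuation

Let $\Omega_\tau:=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\tau\}$. Part (a) of the next lemma is Barvinok's method, and part (b) is a variant that starts from function values.

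**Lemma 2.3.** *Fix $\tau,a\in(0,1]$. There is a constant $C=C(\tau,a)$ with the following property. Let $f$ be analytic on $\Omega_\tau$, with $f(0)=0$ and $\operatorname{Re}f\le A$, where $A\ge1$. Let $\varepsilon\in(0,1/2)$. Then $f(1)$ can be computed within $\varepsilon$, in time polynomial in $\log(A/\varepsilon)$, from either of the following:*

*(a) the first $\lceil C\log(A/\varepsilon)\rceil$ Taylor coefficients of $f$ at $0$, each within $(\varepsilon/A)^C$;*

*(b) the values of $f$ at no more than $\lceil C\log(A/\varepsilon)\rceil$ prescribed points of $[0,a]$, each within $(\varepsilon/A)^C$.*

*Proof.* (a) By [1, Lemma 2.2.3], there are $r>1$ and a polynomial $g$, depending only on $\tau$, such that $g(0)=0$, $g(1)=1$, and $g$ maps $\{|z|\le r\}$ into $\Omega_\tau$. By Carathéodory's inequality, the $j$th Taylor coefficient $c_j$ of $f\circ g$ satisfies $|c_j|\le2Ar^{-j}$. So $c_1+\dots+c_m$ is within $\varepsilon/2$ of $f(1)$ for some $m=O(\log(A/\varepsilon))$. This sum is an explicit linear combination of the first $m$ coefficients of $f$. Its weights have modulus at most $\|g\|_1^m$, where $\|g\|_1\ge1$ is the sum of the moduli of the coefficients of $g$. This proves (a).

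(b) Decrease $a$ so that $a\le\tau/10$. Carathéodory's inequality gives $|f|\le2A$ on $|z|\le\tau/2$. Let $p$ be the polynomial of degree at most $\ell$ that interpolates $f$ at the points $ja/\ell$, $0\le j\le\ell$. Hermite's remainder formula on the circle $|z|=\tau/2$ gives, for $|z|\le a$,
$$|f(z)-p(z)|\le2A\cdot\frac{\tau/2}{\tau/2-a}\Big(\frac{2a}{\tau/2-a}\Big)^{\ell+1}\le 2A\,2^{-\ell}.$$
On the same disk, the moduli of the Lagrange basis polynomials sum to at most
$$\sum_{j=0}^\ell\frac{(2\ell)^\ell}{j!\,(\ell-j)!}\le(4e)^\ell .$$
By Cauchy's estimate, values known within $\varepsilon'$ thus determine the $i$th coefficient of $f$ within $a^{-i}\big(2A\,2^{-\ell}+(4e)^\ell\varepsilon'\big)$. Take $\ell$ to be a sufficiently large multiple of $\log(A/\varepsilon)$, and then $\varepsilon'$ to be a sufficiently high power of $\varepsilon/A$. This provides the data needed in (a). ∎

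## 3. Properties of the real system

We need two facts about the system without defects. The first is the total variation form of Birkhoff's inequality. Throughout this section, $\eta$ and $\eta'$ are boundary conditions on $U$ that differ only on one edge $vw$, with $v\in U$.

**Lemma 3.1.** *The marginals at $v$ satisfy $d_{\rm TV}(\mu_\eta,\mu_{\eta'})\le\theta_{vw}$.*

*Proof.* Write $b=b_{vw}$ and $R=e^{4b}$; we may assume $b>0$. The density $Y=\mu_{\eta'}/\mu_\eta$ is proportional to $\exp(\phi_{vw}(s,\eta'_{vw})-\phi_{vw}(s,\eta_{vw}))$, and this exponent lies in $[-2b,2b]$. So $Y$ has mean $1$ under $\mu_\eta$ and takes values in an interval $[l,lR]$ with $l>0$. Bounding the convex function $(y-1)_+$ by its chord on this interval gives
$$d_{\rm TV}(\mu_\eta,\mu_{\eta'})=\mathbb E(Y-1)_+\le\frac{(1-l)(lR-1)}{l(R-1)}=\frac{R+1-lR-1/l}{R-1}.$$
Since $lR+1/l\ge2\sqrt R$, this is at most $(\sqrt R-1)/(\sqrt R+1)=\tanh b$. ∎

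**Lemma 3.2.** *Suppose that $\sum_ub_{ux}\le B$ for every vertex $x$. For all $P\subseteq U$ and $\alpha\in S_P$,*
$$r_\eta(\alpha)\le e^{2B|P|},\qquad |r_\eta(\alpha)-r_{\eta'}(\alpha)|\le4\theta_{vw}\,e^{2B|P|}.$$
*The first bound holds for every boundary condition, including the empty one.*

*Proof.* Changing the spins on $P$ changes $E_{U,\eta}$ by at most $2B|P|$. Hence $r_\eta(\alpha)\le e^{2B|P|}r_\eta(\alpha')$ for every $\alpha'\in S_P$. The average of $r_\eta(\alpha')$ over $\alpha'\sim\pi_P$ equals $1$, which gives the first bound.

Replacing $\eta$ by $\eta'$ changes the energy by at most $2b$, where $b=b_{vw}$. So it changes $r_\eta(\alpha)$ by a factor in $[e^{-4b},e^{4b}]$. The difference is then at most $(1-e^{-4b})e^{2B|P|}$, and $1-e^{-4b}\le2(1-e^{-2b})\le4\tanh b$. ∎

## 4. Zero-free region for spin systems with defects

**Theorem 4.1.** *Suppose that $(b_{uv})$ is $(K,B)$-subcritical and that, for every vertex $v$,*
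$$\sum_{P\ni v}\|m_P\|_1\,(2e^{2B})^{|P|}\le\frac1{100K^2}. \tag{6}$$
*Then $|\Xi(V)|\ge2^{-n}\,\Xi^0(V)$.*

For the rest of this section we assume these hypotheses and set
$$\lambda:=\frac1{10K^2}.$$
The right-hand side of (6) is then $\lambda/10$. The theorem will follow from the next lemma.

**Lemma 4.2.** *For every $U\subseteq V$ and every boundary condition $\eta$ on $U$, the following hold.*

1. *$Q(U,\eta)\ne0$.*
2. *For all $v\in U$ and $s\in S_v$, we have $|Q(U-v,\eta^s)|\le2|Q(U,\eta)|$.*
3. *If $\eta'$ differs from $\eta$ only on an edge $vw$ with $v\in U$, then $Q(U,\eta')/Q(U,\eta)=e^\zeta$ for some $\zeta\in\mathbb C$ with $|\zeta|\le\lambda\,\theta_{vw}\,\chi_U(v)$.*

We use induction on $|U|$. If $U$ is empty, then $Q=1$ and items 2 and 3 are vacuous. Now fix $U$, $\eta$ and $v\in U$, and assume the lemma for all smaller sets. Choose any $s_0\in S_v$ and put
$$c:=Q(U-v,\eta^{s_0})\ne0,\qquad\rho:=\lambda(\chi_U(v)-1).$$
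We record that
$$\rho+\lambda=\lambda\chi_U(v)\le\frac1{10K},\qquad\text{and hence}\qquad(\rho+\lambda)^2\le\frac\lambda{10}. \tag{7}$$
Two consequences of the induction hypothesis control the two sums in (5).

**Consequence 4.3.** *There is a function $\xi:S_v\to\mathbb C$ such that, for all $s,s'\in S_v$,*
$$Q(U-v,\eta^s)=c\,e^{\xi(s)},\qquad|\xi(s)|\le\rho,\qquad|\xi(s)-\xi(s')|\le\rho .$$

*Proof.* The boundary conditions $\eta^s$ and $\eta^{s'}$ differ only on edges $uv$ with $u\in U-v$. Change these edges one at a time, applying item 3 to $U-v$ at each step. By (4),
$$\frac{Q(U-v,\eta^s)}{Q(U-v,\eta^{s'})}=e^{\zeta(s,s')},\qquad|\zeta(s,s')|\le\lambda\sum_{u\in U-v}\theta_{uv}\chi_{U-v}(u)=\rho .$$
Set $\xi(s):=\zeta(s,s_0)$. The number $\xi(s)-\xi(s')-\zeta(s,s')$ lies in $2\pi i\mathbb Z$ and has modulus at most $3\rho<2\pi$, so it is zero. ∎

Let $F_\eta$ be the second sum in (5), divided by $c$.

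**Consequence 4.4.** *We have $|F_\eta|\le\lambda/10$. If $\eta'$ differs from $\eta$ only on an edge $vw$, then $c$ and $\xi$ are the same for $\eta'$ as for $\eta$, and $|F_\eta-F_{\eta'}|\le0.4\,\lambda\theta_{vw}$.*

*Proof.* Let $v\in P\subseteq U$ and $\alpha\in S_P$. Remove the vertices of $P-v$ from $U-v$ one at a time, using item 2 at each step. With Consequence 4.3 this gives
$$|Q(U\setminus P,\eta^\alpha)|\le2^{|P|-1}|Q(U-v,\eta^{\alpha_v})|\le2^{|P|-1}e^\rho|c|\le2^{|P|}|c| .$$
The bound on $|F_\eta|$ now follows from the first part of Lemma 3.2 and (6).

Since $v\in P$, the edge $vw$ is not a boundary edge of $U\setminus P$. Hence $\eta^\alpha=(\eta')^\alpha$. So $c$ and $\xi$ are unchanged, and the only factors of $F_\eta$ that change are the $r_\eta(\alpha)$. The second part of Lemma 3.2 and (6) give the last claim. ∎

### Inductive proof of Lemma 4.2

By Lemma 2.2 and Consequence 4.3,
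$$x_\eta:=\frac{Q(U,\eta)}{c}=\sum_s\mu_\eta(s)e^{\xi(s)}+F_\eta .$$
Since $\rho\le0.1$, we have $e^\rho-1\le1.1\rho$. As $\mu_\eta$ is a probability vector,
$$|x_\eta-1|\le1.1\rho+\lambda/10\le d,\qquad\text{where } d:=1.1(\rho+\lambda)\le0.11 .$$
This proves item 1. It also gives $|Q(U,\eta)|\ge0.89|c|$, while $|Q(U-v,\eta^s)|\le e^{0.1}|c|$. Item 2 follows.

For item 3, note that $|e^{\xi(s)}-e^{\xi(s')}|\le\rho e^\rho$ for all $s,s'$. Couple $\mu_\eta$ and $\mu_{\eta'}$ optimally. Lemma 3.1 and Consequence 4.4 then give
$$|x_{\eta'}-x_\eta|\le\theta_{vw}\,(\rho e^\rho+0.4\lambda).$$
Both points lie in the disk $|x-1|\le d$, on which the principal logarithm has Lipschitz constant $1/(1-d)$. So $\zeta:=\operatorname{Log}x_{\eta'}-\operatorname{Log}x_\eta$ satisfies
$$|\zeta|\le\theta_{vw}\,\frac{\rho e^\rho+0.4\lambda}{1-d}.$$
By (7),
$$\rho e^\rho+0.4\lambda\le\rho+1.1\rho^2+0.4\lambda\le\rho+0.51\lambda,$$
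whereas
$$(1-d)(\rho+\lambda)=\rho+\lambda-1.1(\rho+\lambda)^2\ge\rho+0.89\lambda .$$
Therefore $|\zeta|\le\theta_{vw}(\rho+\lambda)=\lambda\theta_{vw}\chi_U(v)$. This completes the induction. ∎

*Proof of Theorem 4.1.* Start with $U=V$ and apply item 2 of Lemma 4.2 $n$ times. This gives $1\le2^n|Q(V)|$. ∎

## 5. Zero-free region for quantum perturbations

We now express $W$ as a family of defects. The following standard tree estimate will be used to verify (6).

Let $(X_a)$ be a finite indexed family of non-empty subsets of $V$. A set $\mathcal A$ of indices is *connected* if the intersection graph of $(X_a)_{a\in\mathcal A}$ is connected. It *covers* the vertices of $\bigcup_{a\in\mathcal A}X_a$.

**Lemma 5.1.** *Suppose that $|X_a|\le k$ and $y_a\ge0$ for all $a$, and that $\sum_{a:\,v\in X_a}y_a\le\gamma\le1/(ek)$ for all $v$. Then, for every $v$,*
$$\sum_{\mathcal A\text{ connected, covering }v}\ \prod_{a\in\mathcal A}y_a\le e^{e\gamma}-1 .$$

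*Proof.* Let $\Sigma_t$ be one plus the maximum over $v$ of this sum restricted to $|\mathcal A|\le t$. Then $\Sigma_0=1$.

Given $\mathcal A$, remove the indices $a$ with $v\in X_a$. Each remaining component covers a vertex $u\in X_a$ for some removed $a$. Assign the component to one such pair $(a,u)$. Distinct components cover disjoint sets, so they receive distinct pairs. Hence
$$\Sigma_t\le\max_v\prod_{a:\,v\in X_a}\big(1+y_a\Sigma_{t-1}^k\big)\le\exp\big(\gamma\Sigma_{t-1}^k\big).$$
If $\Sigma_{t-1}\le e^{e\gamma}$, then $\Sigma_{t-1}^k\le e$, and so $\Sigma_t\le e^{e\gamma}$. ∎

*Proof of Theorem 1.2.* Work in the basis of Section 2.1. Expand each $W_X$ into at most $4^k$ Pauli strings on $X$, each with a coefficient of modulus at most $\|W_X\|$. This gives $W=\sum_aw_a\mathsf P_a$. Let $X_a$ be the set $X$ from which $\mathsf P_a$ arose. Then
$$\sum_{a:\,v\in X_a}|w_a|\le4^k\kappa\le1\qquad\text{for all }v. \tag{8}$$
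Fix an order on the indices, and define
$$\widetilde Z_N:=\operatorname{tr}\Big(e^{-H_{\rm loc}/N}\prod_a\Big(I-\frac{w_a}N\mathsf P_a\Big)\,e^{-H_J/N}\Big)^N .$$
The matrix being raised to the $N$th power equals $I-(H+W)/N+O(N^{-2})$. Hence $\widetilde Z_N\to Z(H+W)$.

*The defects.* Expand all the products over $a$. A term of the expansion is specified by a set $\mathcal F$ of *insertions* $(a,j)$, with $1\le j\le N$, and has coefficient $\prod_{(a,j)\in\mathcal F}(-w_a/N)$. Let $O_{v,j}$ be the ordered product of the Pauli matrices that these insertions apply to qubit $v$ in the $j$th factor. Put
$$\omega_v^{\mathcal F}(\sigma):=\frac{\prod_{j=1}^N(T_vO_{v,j})(\sigma(j-1),\sigma(j))}{\operatorname{tr}e^{-h_v}} .$$
As in (2),
$$\frac{\widetilde Z_N}{Z_0}=\sum_{\mathcal F}\prod_{(a,j)\in\mathcal F}\Big(-\frac{w_a}N\Big)\sum_{(\sigma_v)}\ \prod_v\omega_v^{\mathcal F}(\sigma_v)\,\exp\Big(\sum_{\{u,v\}}J_{uv}\langle\sigma_u,\sigma_v\rangle\Big).$$
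The function $\omega_v^{\mathcal F}$ depends only on the insertions $(a,j)$ with $v\in X_a$. It equals $\pi_v^N$ if there are none.

Associate the set $X_a$ with the insertion $(a,j)$, and split $\mathcal F$ into connected components. These cover disjoint sets of qubits. Define
$$m_P:=\sum_{\mathcal F\text{ connected, covering exactly }P}\ \prod_{(a,j)\in\mathcal F}\Big(-\frac{w_a}N\Big)\bigotimes_{v\in P}\omega_v^{\mathcal F}.$$
Consider the spin system whose spins are worldlines, with $\pi_v=\pi_v^N$, $\phi_{uv}=J_{uv}\langle\cdot,\cdot\rangle$, $b_{uv}=|J_{uv}|$, and these defects. For this system,
$$\widetilde Z_N=Z_0\,\Xi(V),\qquad Z_N=Z_0\,\Xi^0(V).$$

*The size of the defects.* Each $O_{v,j}$ is diagonal or anti-diagonal, and its non-zero entries have modulus one. Since $T_v$ has non-negative entries, the entrywise modulus of $T_vO_{v,j}$ is $T_v$ or $T_v\mathsf X$. By (3), $\|\omega_v^{\mathcal F}\|_1\le1$, regardless of the size of $h_v$.

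For a fixed index $a$, summing $\prod(|w_a|/N)$ over its possible non-empty sets of insertion times gives
$$(1+|w_a|/N)^N-1\le e^{|w_a|}-1\le2|w_a| .$$
Let $y_a:=2(2e^{2B})^k|w_a|$. A set $\mathcal A$ of indices covers at most $k|\mathcal A|$ qubits, so
$$\sum_{P\ni v}\|m_P\|_1(2e^{2B})^{|P|}\le\sum_{\mathcal A\text{ connected, covering }v}\ \prod_{a\in\mathcal A}y_a .$$
By (8), Lemma 5.1 applies with $\gamma=2(8e^{2B})^k\kappa=1/(600kK^2)$. The last sum is therefore at most $e^{e\gamma}-1\le2e\gamma<1/(100K^2)$, which is (6).

Theorem 4.1 now gives $|\widetilde Z_N|\ge2^{-n}Z_N$ for every $N$. Let $N\to\infty$. ∎

The algorithms use the theorem in the following form.

**Corollary 5.2.** *Let $H$ be $(K,B)$-subcritical, and let $W$ be Hermitian and $k$-local with $\|W\|_{\rm loc}\le\kappa/4$. Put $\tau:=\kappa/(2B)$. Then*
$$f(z):=\log\frac{Z(H_{\rm loc}+z(H_J+W))}{Z_0}$$
*has an analytic branch on $\Omega_\tau$ that is real on $[0,1]$. It satisfies $f(0)=0$ and $\operatorname{Re}f\le2n(B+1)$.*

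*Proof.* Given $z\in\Omega_\tau$, choose $t\in[0,1]$ with $|z-t|<\tau$. The Hamiltonian $H_{\rm loc}+tH_J$ is $(K,B)$-subcritical. The remainder $(z-t)H_J+zW$ is $k$-local, with local norm at most $\tau B+2\cdot\kappa/4=\kappa$. By Theorem 1.2 the partition function has no zero on the convex set $\Omega_\tau$. It is positive on $[0,1]$, so the required branch exists. Finally, the Lie product formula and (3) give
$$\operatorname{Re}f(z)\le|z|\,\|H_J+W\|\le2n(B+1).\qquad∎$$

## 6. The algorithms

Since $Z_0$ is explicit, in both theorems it suffices to approximate $f(1)$ within $\varepsilon$.

### 6.1 Bounded degree

*Proof of Theorem 1.4.* By Corollary 5.2 and Lemma 2.3(a), we need the first $m=O(\log(n/\varepsilon))$ Taylor coefficients of $f$, to inverse polynomial accuracy. We compute them from connected sets of terms, as in [15, 17].

List the terms of $H_J+W$ as $(R_a)$. For a set $\mathcal A$ of terms, let $f_{\mathcal A}$ be the power series defined like $f$, but with only the terms in $\mathcal A$ retained. Put
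$$g_{\mathcal A}:=\sum_{\mathcal B\subseteq\mathcal A}(-1)^{|\mathcal A\setminus\mathcal B|}f_{\mathcal B},\qquad\text{so that}\qquad f=\sum_{\mathcal A}g_{\mathcal A}.$$
If each $R_a$ is given its own variable, then $g_{\mathcal A}$ collects the monomials that involve exactly the variables of $\mathcal A$. Hence $g_{\mathcal A}=O(z^{|\mathcal A|})$. Also $g_{\mathcal A}=0$ when $\mathcal A$ is disconnected, because the normalized trace factors over disjoint sets of qubits.

So only connected sets with $|\mathcal A|\le m$ contribute. Each term meets at most $kD$ others. There are thus at most $nD(ekD)^m$ such sets, and they can be listed in time $\operatorname{poly}(n)\,e^{O(m)}$ [17]. Each has at most $2^m$ subsets $\mathcal B$. Each $f_{\mathcal B}$ involves at most $km$ qubits. Its first $m$ coefficients are obtained by exponentiating a matrix of dimension at most $2^{km}$ over $\mathbb C[z]/(z^{m+1})$, and taking the logarithm of the normalized trace.

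It remains to check the precision. Shift each $h_v$ by a rational multiple of the identity so that its least eigenvalue lies in $[0,1]$. This does not change $f$. Measure a matrix polynomial by the sum of the operator norms of its coefficients. On the qubits covered by $\mathcal B$, the Dyson series shows that
$$\exp\Big(-t\Big(\sum_vh_v+z\sum_{a\in\mathcal B}R_a\Big)\Big),\qquad 0\le t\le1,$$
has norm at most $e^{Bm}$. Scaling and squaring uses a number of squarings polynomial in the input length, and each squaring loses $O(m)$ bits. The constant term of the trace is at least $e^{-km}$. Hence polynomially many bits suffice throughout. ∎

### 6.2 Unbounded degree

We use the following result, which is the high-temperature theorem in Section 2 of [23].

**Theorem 6.1 (Yin and Zhang).** *Consider a simple graph on $n$ vertices, with a probability vector $p_v$ on $[q]$ at each vertex and a matrix $A_{vu}$ with entries in $[0,1]$ on each edge. Suppose that, for all $v$ and all $i\in[q]$,*
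$$\sum_{u\sim v}\sum_{j\in[q]}p_u(j)\,(1-A_{vu}(i,j))\le\frac1{100}.$$
*Then $\mathbb E\prod_{uv}A_{uv}(i_u,i_v)$, where the $i_v\sim p_v$ are independent, can be approximated deterministically to relative error $\varepsilon$ using $\operatorname{poly}(n,q,1/\varepsilon)$ arithmetic operations and comparisons.*

The next two lemmas reduce a weakly coupled quantum Ising model to such a system. The usual commutator bound for the Trotter error grows with the fields, so we first prove a bound that does not.

**Lemma 6.2.** *If $\sum_u|J_{uv}|\le1$ for all $v$, then $|\log Z_M-\log Z(H)|\le e^6n/\sqrt M$ for every $M\ge1$.*

*Proof.* Let $N=ML$, and consider the representation (2) of $Z_N$. For an edge $uv$, put $Y_j:=\sigma_u(j)\sigma_v(j)$ and
$$\overline Y:=\frac1N\sum_{j=0}^{N-1}Y_j,\qquad\widehat Y:=\frac1M\sum_{i=0}^{M-1}Y_{iL}.$$
Under $\pi_v^N$, the restriction of a worldline to the multiples of $L$ has law $\pi_v^M$. So replacing $\overline Y$ by $\widehat Y$ on every edge turns $Z_N$ into $Z_M$.

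We first compare the two averages under $\pi_u^N\otimes\pi_v^N$. For $0\le j\le N$,
$$\psi(j):=\mathbb E\,Y_0Y_j=\prod_{x\in\{u,v\}}\frac{\operatorname{tr}(T_x^{N-j}\mathsf Z\,T_x^j\mathsf Z)}{\operatorname{tr}T_x^N}.$$
Diagonalizing $T_u$ and $T_v$ shows that $\psi$ is a non-negative combination of real exponentials in $j$. Thus $\psi$ is convex with values in $[0,1]$, and its total variation is at most $2$. By shift invariance,
$$\mathbb E\,\overline Y^2=\mathbb E\,\overline Y\widehat Y=\frac1N\sum_{j=0}^{N-1}\psi(j),\qquad\mathbb E\,\widehat Y^2=\frac1M\sum_{i=0}^{M-1}\psi(iL).$$
Consequently
$$\mathbb E(\widehat Y-\overline Y)^2=\frac1M\sum_{i=0}^{M-1}\Big(\psi(iL)-\frac1L\sum_{l=0}^{L-1}\psi(iL+l)\Big)\le\frac2M .$$

Now make the replacement one edge at a time. In each intermediate system, the energy involving $u$ or $v$ lies in $[-2,2]$. So the Gibbs marginal of $(\sigma_u,\sigma_v)$ has density at most $e^4$ with respect to $\pi_u^N\otimes\pi_v^N$. Writing $\mathbb E'$ for the Gibbs expectation, we get $\mathbb E'|\widehat Y-\overline Y|\le e^4\sqrt{2/M}$.

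The replacement at $uv$ multiplies the partition function by $\mathbb E'\exp(J_{uv}(\widehat Y-\overline Y))$, where the exponent lies in $[-2,2]$. Bound this factor below by Jensen's inequality, and above using $e^x\le1+e^2|x|$ for $|x|\le2$. Its logarithm then has modulus at most $e^6|J_{uv}|\sqrt{2/M}$. Sum over the edges, use $\sum_{\{u,v\}}|J_{uv}|\le n/2$, and let $L\to\infty$. ∎

There are still $2^M$ worldlines per qubit. We reduce this number by approximating a mean in Hilbert space, as in kernel herding [4] and the compression step of [23].

**Lemma 6.3.** *Given $h_v$, $M$ and $q$, one can deterministically find worldlines $\sigma^1,\dots,\sigma^q\in\{\pm1\}^M$ in $\operatorname{poly}(M,q)$ operations such that the following holds. For every $y\in\mathbb R^M$ with $\langle y,y\rangle\le1$,*
$$\Big|\frac1q\sum_{i=1}^qe^{\langle\sigma^i,y\rangle}-\mathbb E_{\sigma\sim\pi_v^M}e^{\langle\sigma,y\rangle}\Big|\le\frac{e^2}{\sqrt q}\ \mathbb E_{\sigma\sim\pi_v^M}e^{\langle\sigma,y\rangle}.$$

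*Proof.* Let $\Psi(y):=\bigoplus_{j\ge0}y^{\otimes j}/\sqrt{j!}$, so that $\langle\Psi(y),\Psi(y')\rangle=e^{\langle y,y'\rangle}$. Put
$$\Phi:=\Big\|\frac1q\sum_i\Psi(\sigma^i)-\mathbb E\,\Psi(\sigma)\Big\|^2 .$$
Every worldline has $\|\Psi(\sigma)\|^2=e$. So $\mathbb E\,\Phi\le e/q$ when the $\sigma^i$ are independent samples from $\pi_v^M$.

Fix the $qM$ signs one at a time. At each step choose a value of positive conditional probability that does not increase the conditional expectation of $\Phi$. To compute this expectation, expand the squared norm. The terms $e^{\langle\sigma^i,\sigma^i\rangle}$ equal $e$. Every other term is a multiple of $\mathbb E\,e^{\langle\sigma,\sigma'\rangle}$, for two independent worldlines with some coordinates fixed. Such an expectation is a ratio of traces of products of $O(M)$ matrices of size $4\times4$. The factors are $T_v\otimes T_v$, the matrix $e^{\mathsf Z\otimes\mathsf Z/M}$, and projections onto the fixed coordinates.

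The resulting list has $\Phi\le e/q$. By Cauchy–Schwarz, the error at $y$ is at most $\sqrt\Phi\,\|\Psi(y)\|\le e/\sqrt q$. Since $e^{\langle\sigma,y\rangle}\ge e^{-1}$ for every $\sigma$, the claim follows. ∎

*Proof of Theorem 1.3.* Apply Corollary 5.2 with $W=0$ and $k=2$, and Lemma 2.3(b) with $a=1/(200B)$. It suffices to compute $f(z)$ at $O(\log(n/\varepsilon))$ points $z\in[0,a]$, each within some $\varepsilon'=(\varepsilon/n)^{O_{K,B}(1)}$.

Fix such a point $z$. The couplings $zJ$ have absolute row sums at most $1/200$. By Lemma 6.2, some $M=O((n/\varepsilon')^2)$ ensures that $f(z)$ is within $\varepsilon'/3$ of
$$\log\mathbb E\exp\Big(\sum_{\{u,v\}}zJ_{uv}\langle\sigma_u,\sigma_v\rangle\Big),\qquad\sigma_v\sim\pi_v^M\text{ independent}. \tag{9}$$

Next, one vertex at a time, replace $\pi_v^M$ by the uniform distribution on the list $\sigma_v^1,\dots,\sigma_v^q$ from Lemma 6.3. When the other worldlines are fixed, the integrand is a positive multiple of $e^{\langle\sigma_v,y\rangle}$, where $y=\sum_uzJ_{uv}\sigma_u$ satisfies $\langle y,y\rangle\le1$. Each replacement thus multiplies the expectation by a factor within $e^2/\sqrt q$ of $1$. For a suitable $q=O((n/\varepsilon')^2)$, the total change in (9) is at most $\varepsilon'/3$.

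Up to the known factor $\exp(z\sum_{\{u,v\}}|J_{uv}|)$, the resulting expectation has the form in Theorem 6.1, with each $p_v$ uniform and
$$A_{uv}(i,j):=\exp\big(zJ_{uv}\langle\sigma_u^i,\sigma_v^j\rangle-z|J_{uv}|\big)\in(0,1].$$
We have $1-A_{uv}(i,j)\le2z|J_{uv}|$ and $2zB\le1/100$. So Theorem 6.1 approximates the logarithm of this expectation within $\varepsilon'/3$, using $\operatorname{poly}(n/\varepsilon')$ operations. ∎

We close by noting what these results do not cover. The radius $\kappa$ tends to zero as $K\to\infty$, and the exponents in our running times then diverge. In particular, we make no claim at the single point $\beta=\beta_c(\Delta)$. Also, two-qubit interactions that are not of the form $\mathsf Z_u\mathsf Z_v$ are allowed only as small perturbations. Whether $\beta_c(\Delta)$ is the threshold for arbitrary two-qubit interactions of norm at most one is not decided here.
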